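\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newcommand{\Co}{\mathbb C}
\newcommand{\Ro}{\mathbb R}
\newcommand{\Qo}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Di}{\mathbb D}
\newcommand{\To}{\mathbb T}
\newcommand{\Ba}{\mathbb B}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
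\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{A Retraction Theorem and Non-Extendable Matrices with Entries in $H^{\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a ball or a polydisc of dimension at least two, or a covering of a bounded domain with $C^2$ boundary in $\Co^n$, $n\ge2$. We prove that the Banach algebra $H^\infty(X)$ retracts onto $H^\infty(W)$ for every simply connected domain $W$ in every $\Co^N$. It follows that left invertible matrices over $H^\infty(X)$ need not extend to invertible ones, that $H^\infty(X)$ has infinite stable rank, and that every simply connected compact polyhedron is a retract of its maximal ideal space.
\end{abstract}

\section{Introduction.}

{\bf 1.1.} Let $\Di\subset\Co$ be the open unit disc, and let $\Omega$ be either the open unit ball $\Ba\subset\Co^2$ or the bidisc $\Di^2$. A connected complex manifold $X$ will be called {\em admissible} if, for one of these two domains,
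\begin{equation}\label{adm}
\begin{array}{l}
\mbox{\em there are holomorphic maps }\ \iota_\nu:\Omega\to X,\ \ \pi_\nu:X\to\Omega,\ \ \gamma:X\to\Di\\
\mbox{\em such that }\ \pi_\nu\circ\iota_\nu\to{\rm id}\ \mbox{\em locally uniformly and }\ \gamma(\iota_\nu(0))\to1 .
\end{array}
\end{equation}
The basic examples are balls and polydiscs of dimension at least two. Our subject is the algebra $H^\infty(X)$ of bounded holomorphic functions on $X$.

An $n\times k$ matrix over a commutative ring is {\em extendable} if it consists of the first $k$ columns of an invertible $n\times n$ matrix. Such a matrix is left invertible, and the ring is called {\em Hermite} if the converse always holds. Tolokonnikov [To] proved that $H^\infty$ of a finite bordered Riemann surface is Hermite. Using a Grauert type theorem on maximal ideal spaces, Brudnyi [Br1] proved the same for all $\pi_1$-injective domains in coverings of such surfaces; further results are in [Br3], [BS]. On a ball or a polydisc, Grauert's theorem always provides a holomorphic extension, and the problem is whether one can be found that is invertible over $H^\infty$. We show that in general it cannot.

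\begin{Th}\label{mat}
Let $X$ be admissible and $1\le k\le n-2$. There are an $n\times k$ matrix $A$ and a $k\times n$ matrix $A'$ with entries in $H^\infty(X)$ such that $A'A=I_k$, but $A$ is not extendable over $H^\infty(X)$.
\end{Th}

\begin{Rem}
{\rm For $k\ge n-1$ left invertible matrices are extendable over any commutative ring, so the range of $k$ is sharp. To the best of our knowledge, it was not known for any ball or polydisc of dimension $\ge2$ whether $H^\infty$ is Hermite.

Hayashi constructed a Riemann surface $R$ with $H^\infty(R)\cong H^\infty(\Di^2)$; see [Ha, \S1]. The conclusion of Theorem \ref{mat} therefore holds for $R$. Thus the theorem of [Br1] does not extend to all Riemann surfaces, even for matrices known to be left invertible.}
\end{Rem}

\begin{Ex}
{\rm (a) $\Omega$ is admissible. Take for $\iota_\nu$ automorphisms such that the first coordinate of $\iota_\nu(0)$ tends to $1$, and put $\pi_\nu=\iota_\nu^{-1}$, $\gamma=z_1$.

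(b) A connected manifold having an admissible holomorphic retract is admissible. This covers all balls and polydiscs of dimension $\ge2$. A connected unbranched covering of an admissible manifold is admissible, because the $\iota_\nu$ lift.

(c) Every bounded domain $X\subset\Co^n$, $n\ge2$, with $C^2$ boundary is admissible. Indeed, let $p\in\partial X$ be a point farthest from the origin. By [DGZ, Th.1.1] or [KZ, Th.3.1] (see also [FM]), there are points $q_\nu\to p$ and injective holomorphic maps $f_\nu$ of $X$ into the unit ball of $\Co^n$ such that $f_\nu(q_\nu)=0$ and $f_\nu(X)$ contains the concentric ball of radius $r_\nu\to1$. Put $\iota_\nu(z)=f_\nu^{-1}(r_\nu z,0)$, let $\pi_\nu$ consist of the first two coordinates of $f_\nu$, and let $\gamma(z)=|p|^{-2}\sum z_j\bar p_j$.}
\end{Ex}

{\bf 1.2.} Theorem \ref{mat} follows from the main result of the paper, which says that every admissible $H^\infty(X)$ is a universal algebra.

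\begin{Th}\label{main}{\bf (The Retraction Theorem)}
Let $X$ be admissible. Let $W$ be a simply connected domain in $\Co^N$, with $N$ arbitrary, or a convex domain in a separable complex Banach space. Then there are a holomorphic map $F:X\to W$ and a unital algebra homomorphism $\Phi:H^\infty(X)\to H^\infty(W)$ of norm one such that
$$
\Phi(f\circ F)=f\qquad\mbox{for all}\ \ f\in H^\infty(W).
$$
\end{Th}

Consequently, a system of polynomial equations over $H^\infty(W)$ is solvable if and only if its pullback by $F$ is solvable over $H^\infty(X)$. Every obstruction to solvability that occurs on a simply connected domain of any dimension already occurs on $\Ba$ and on $\Di^2$.

\begin{Rem}
{\rm Simple connectivity cannot be omitted. If $X=\Ba$ and $W$ is an annulus about $0$, then $F$ has a square root in $H^\infty(X)$, while $z$ has none in $H^\infty(W)$.

Taking for $W$ a spherical shell in $\Co^2$ and using Hartogs' theorem, one sees that a column over $H^\infty(X)$ which is bounded away from zero need not be left invertible. This uses only the $H^\infty(W)$-linearity of $\Phi$. In Theorem \ref{mat} a left inverse is given, and the obstruction is topological. It is detected by the multiplicativity of $\Phi$.}
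\end{Rem}

{\bf 1.3.} Let $\cM(X)$ be the maximal ideal space of $H^\infty(X)$. Su\'arez [Su] proved that $\dim\cM(\Di)=2$ and $H^2(\cM(\Di),\Z)=0$. Treil [Tr] proved that $H^\infty(\Di)$ has Bass stable rank one, and the same holds on coverings of finite bordered surfaces [Br2]. Infinite stable rank was known for bounded Dirichlet series [MS], which are functions of infinitely many variables. It turns out that two variables suffice.

\begin{Cor}\label{rank}
If $X$ is admissible, then $H^\infty(X)$ has infinite Bass stable rank. It has stably free modules which are not free, of every rank $\ge2$.
\end{Cor}

\begin{Cor}\label{top}
If $X$ is admissible, then every connected, simply connected compact polyhedron is homeomorphic to a retract of $\cM(X)$. In particular, $\cM(X)$ has infinite covering dimension, and its \v{C}ech cohomology group $H^j(\cM(X),\Z)$ has a direct summand $\Z$ for every $j\ge2$.
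\end{Cor}

The next statement contrasts with Bourgain's theorem [Bou] that polydisc algebras in different numbers of variables are not isomorphic.

\begin{Cor}\label{iso}
The Banach spaces $H^\infty(X)$, $X$ admissible, are all isomorphic.
\end{Cor}

{\bf 1.4.} To prove Theorem \ref{main} we lift analytic discs of $W$ approximately to $X$ and pass to a limit, as in Hoffman's construction of analytic discs in $\cM(\Di)$ [Ho]. The difficulty is that two discs which meet in $W$ must have limits which meet in $\cM(X)$. So we must prevent bounded holomorphic functions from separating certain points at which $F$ takes the same value.

In Section 2 we modify $F$ so that given boundary points with the same value are nearly joined by complex curves on which $F$ is constant. This is where two variables are needed. In Section 3 we place small copies of the whole configuration along these curves, and then copies of the copies. Any bounded holomorphic map is almost constant along the curves of some copy. In Sections 4 and 5 this is applied to one value of $F$ at a time. Section 6 contains the applications.

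The sums of localized functions in Section 3 are modelled on constructions of inner functions in the ball [Al], [Lo]. The induction in Section 5 follows the pattern of the partite construction of Ramsey theory [NR].

\section{Construction of Level Curves.}

{\bf 2.1.} Let $m$ be normalized Lebesgue measure on $\To=\partial\Di$, and let $\|\cdot\|_2$ be the norm of vector-valued $L^2(m)$. Finite-dimensional spaces carry Euclidean norms. For a compact set $K$ and an open set $W$, we denote by $\cO(K,W)$ the set of maps holomorphic near $K$ which send $K$ into $W$. By $\cB_l$ we denote the set of holomorphic maps $G:\Omega\to\Co^l$ with $|G|\le1$. For $t\in\Db$ put
$$
\cE_t(u):=\int_\To\frac{|u(\zeta)|^2}{|\zeta-t|^2}\,dm(\zeta).
$$
For $t\in\To$ and $u(t)=0$ this is the local Dirichlet integral of [RS].

We treat the two domains together, with the following notation.
$$
\begin{array}{c|c|c}
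 &\Omega=\Ba&\Omega=\Di^2\\ \hline
S&\partial\Ba&\To^2\\
\langle z,w\rangle&z_1\bar w_1+z_2\bar w_2&(z_1\bar w_1+z_2\bar w_2)/2\\
d(z,w)&|1-\langle z,w\rangle|&|z-w|\\
\Delta(\zeta)&(\zeta,0)&(\zeta,\zeta)\\
\lambda(z)&z_2&z_1-z_2\\
b(z)&\lambda(z)(1+z_1)^2&\lambda(z)(1+z_1)^2(1+z_2)^2\\
Z&\{(-1,0)\}&\{z\in\Ob:\ z_1=-1\ {\rm or}\ z_2=-1\}
\end{array}
$$
Put $e:=\Delta(1)$. The zero set of $b$ in $\Ob$ is $\Delta(\Db)\cup Z$. Let $\Aut$ be the identity component of the automorphism group of $\Omega$. Its elements are holomorphic near $\Ob$. On $\Ob$ we have $d(z,w)\le2d(z,y)+2d(y,w)$, and $d(\alpha z,\alpha w)$ is comparable to $d(z,w)$, uniformly for $\alpha$ in a compact subset of $\Aut$ (for the ball see [Ru, 5.1.2, 2.2.2]).

For $0<h<1$ and $a=1-h$ define $\sigma_h\in\Aut$ by
$$
\sigma_h(z)=\Big(\frac{z_1+a}{1+az_1},\frac{\sqrt{1-a^2}\,z_2}{1+az_1}\Big)\quad\mbox{or}\quad
\sigma_h(z)=\Big(\frac{z_1+a}{1+az_1},\frac{z_2+a}{1+az_2}\Big),
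$$
respectively. It fixes $\pm e$, sends $0$ to $\Delta(1-h)$, and satisfies
\begin{equation}\label{contr}
d(\sigma_h(y),e)\le C_Yh\qquad(y\in Y)
\end{equation}
for each compact $Y\subset\Ob\setminus Z$.

\begin{Def}
A {\em test disc} is a holomorphic map $V:\Di\to\Omega$ which extends holomorphically across an open set $T_V\subset\To$ of full measure and maps $T_V$ into $S$. A {\em line} is a test disc of the form $\alpha\circ\Delta$, $\alpha\in\Aut$. A {\em bump} is a map $H=bH_0$ with $H_0\in\cO(\Ob,\Co^N)$.

Given a holomorphic map $H$ on $\Omega$, two points are {\em $H$-linked} if they are the ends of a finite sequence in which any two consecutive points lie in the image of a test disc $V$ with $H\circ V\equiv0$.
\end{Def}

For every test disc $V$ the set $\{\zeta\in T_V:V(\zeta)\in Z\}$ has measure zero.

\medskip
\noindent{\bf 2.2.} We need three lemmas on cutting off. Recall that the Bernstein polynomials of a continuous path $t\mapsto f_t$ in a normed space converge to it uniformly on $[0,1]$. They have the same end points, and they satisfy every affine identity that is satisfied by all the $f_t$.

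\begin{Lm}\label{chi}
For each $\eps>0$ there is a polynomial $\chi_\eps$ with $\chi_\eps(1)=1$ such that, for $\zeta\in\Db$, we have $\dist(\chi_\eps(\zeta),[0,1])<\eps$, and $|\chi_\eps(\zeta)|<\eps$ if $|1-\zeta|\ge\eps$.
\end{Lm}
\Pf Let $f$ map $\Di$ conformally onto a thin ellipse with major axis $[-\eps/2,1]$, with $f(0)=0$ and $f(1)=1$. Take $n$ large and approximate $f(((1+\zeta)/2)^n)$ by a polynomial equal to $1$ at $1$.\fin

\begin{Lm}\label{glue}
Let $K\subset\Co^n$ be compact and convex, $W\subset\Co^N$ a domain, $f_0,f_1\in\cO(K,W)$, and $\eps>0$. There is $J\in\cO(K\times\Db,W)$ such that $J(y,1)=f_1(y)$, and $|J(y,\zeta)-f_0(y)|<\eps$ if $|1-\zeta|\ge\eps$.
\end{Lm}
\Pf Contracting $K$ linearly to a point, and joining two constants in $W$, we obtain a path from $f_0$ to $f_1$ in $\cO(K,W)$. Replace it by a Bernstein polynomial of high degree in $t$, and substitute $t=\chi_{\eps'}(\zeta)$ with $\eps'$ small.\fin

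In the rest of this section $W'\subset W''$ are open sets in $\Co^N$ such that
\begin{equation}\label{loops}
\mbox{\em every loop in $W'$ is contractible in $W''$.}
\end{equation}

\begin{Lm}\label{homot}
Let $F\in\cO(\Ob,W')$ be equal to $x$ on a finite nonempty set $P\subset S$. There is a polynomial $J(z,t)$ in $t$, with coefficients in $\cO(\Ob,\Co^N)$, such that $J(\Ob\times[0,1])\subset W''$, $J(\cdot,0)=F$, $J(\cdot,1)=x$, and $J(p,\cdot)=x$ for $p\in P$.
\end{Lm}
\Pf Fix $p_0\in P$ and put $F_t(z)=F((1-t)z+tp_0)$. For $p\in P$, the path $t\mapsto F_t(p)$ is a loop at $x$. By (\ref{loops}) there is a continuous $\Theta_p:[0,1]^2\to W''$ with $\Theta_p(t,0)=F_t(p)$ and $\Theta_p=x$ on the other three sides of the square. Using Bernstein polynomials, we may assume that $\Theta_p$ is a polynomial in its second variable. Put
$$
J_0(z,t)=F_t(z)+\sum_{p\in P}\big[\Theta_p\big(t,\chi_\eps(\langle z,p\rangle)\big)-F_t(p)\big].
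$$
Then $J_0(\cdot,0)=F$ and $J_0(\cdot,1)=x$. Let $\eps\to0$. The $p$-th summand is uniformly small unless $|1-\langle z,p\rangle|<\eps$, and in that case $F_t(z)-F_t(p)$ is uniformly small. Hence the range of $J_0$ lies within $o(1)$ of the compact set $F(\Ob)\cup\bigcup_p\Theta_p([0,1]^2)\subset W''$, and $J_0(p,t)=x+o(1)$.

Take fixed polynomials $e_p$ with $e_p(q)=\delta_{pq}$ on $P$. Subtract $\sum_p(J_0(p,t)-x)e_p(z)$ from $J_0$, and pass to a Bernstein polynomial in $t$.\fin

\noindent{\bf 2.3.} We now construct the level curves.

\begin{Prop}\label{link}
Let $F\in\cO(\Ob,W')$, let $\cL$ be a finite family of lines, and let $\eta>0$. Let $(L_j,\zeta_j)\in\cL\times\To$, $1\le j\le k$, satisfy $F(L_j(\zeta_j))=x$. Then there are $H\in\cO(\Ob,\Co^N)$, $\alpha\in\Aut$, and $t_j\in\Di$ with $|t_j-\zeta_j|<\eta$, such that
\begin{description}
\item[{\rm(1)}] $H\circ\alpha$ is a bump, and every $L_j(t_j)$ is $H$-linked to $\alpha(0)$;
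\item[{\rm(2)}] $x+H(\Ob)\subset W''$, and $\|x+H\circ L-F\circ L\|_2<\eta$ for $L\in\cL$;
\item[{\rm(3)}] $\cE_{t_j}(H\circ L_j)\le\cE_{\zeta_j}(F\circ L_j-x)+\eta$ for all $j$.
\end{description}
\end{Prop}
\Pf Let $P=\{L_j(\zeta_j)\}$. After composing with an automorphism, we may assume that $-e\in P$. We pass from $F-x$ to $H$ in three steps, each with its own small parameter. At each step we check that the range condition in (2) persists, and that the restrictions to lines (in $L^2$) and the integrals in (3) converge to those of the preceding step. Fixing the parameters in turn then gives (2) and (3).

{\em Step 1.} We define a finite family of functions $v\in\cO(\Ob,\Co)$ with $|v|<1$ in $\Omega$. In the ball, $\Aut$ is doubly transitive on $S$. So for each $p\in P$ we can take
$$
v_p=(z_1^2+z_2^2)\circ\alpha_p,\qquad\alpha_p\in\Aut,\qquad v_p(p)=v_p(-e)=1 .
$$
In the bidisc we take the functions $\bar p_1z_1$ and $\bar p_2z_2$, $p\in P$. Let $\Gamma\subset\Ob$ be the set where some $v$ equals $1$. It contains $P\cup Z$, and it meets the boundary of any line in a finite set.

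With $J$ from Lemma \ref{homot}, put
$$
\chi=1-\prod_v(1-\chi_\eps\circ v),\qquad H_1(z)=J(z,\chi(z))-x .
$$
Then $H_1=0$ wherever some $v$ equals $1$. As $\eps\to0$, the set $\chi(\Ob)$ lies within $o(1)$ of $[0,1]$, so $x+H_1(\Ob)\subset W''$. Also $H_1\to F-x$ boundedly on $\Ob\setminus\Gamma$. Since $J(p,\cdot)=x$, we have $|H_1(L_j(\zeta))|\le C|\zeta-\zeta_j|$ with $C$ independent of $\eps$. The required limits follow by dominated convergence.

{\em Step 2.} Choose $\beta\in\Aut$ with $\beta(-e)=-e$ and $e\notin\beta(\Delta(\To))$. It preserves $Z$, so $b(\beta^{-1}(e))\ne0$. Put
$$
\alpha=\sigma_h^{-1}\circ\beta,\qquad Q=\frac{b\circ\alpha^{-1}}{b(\beta^{-1}(e))},\qquad H_2=QH_1 .
$$
As $h\to0$, the function $Q$ stays bounded and tends to $1$ uniformly on compact subsets of $\Ob\setminus Z$. Since $H_1=0$ on $Z$, we get $H_2\to H_1$ uniformly. Dominated convergence applies again, because $|H_2|\le C|H_1|$.

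Now $H_2\circ\alpha$ is a bump. In particular $H_2$ vanishes on the line $L_0:=\alpha\circ\Delta$, which passes through $\alpha(0)$. Put $\zeta_0=-1$, so that $L_0(\zeta_0)=-e\in P$.

{\em Step 3, the ball.} For small $r>0$ put
$$
H=H_2\prod_{p\in P}\frac{1-r-v_p}{1-(1-r)v_p}.
$$
Then $H\circ\alpha$ is a bump and $|H|\le|H_2|$. As $r\to0$, the product tends to $1$ uniformly on compact subsets of $\Ob\setminus\Gamma$, so $H\to H_2$ uniformly. The map $H$ vanishes on $\Sigma_p=\{z\in\Ba:v_p(z)=1-r\}$. This curve is the image of the strip $(1-r)\cosh(2\,{\rm Im}\,\theta)<1$ under
$$
\theta\mapsto\alpha_p^{-1}(\sqrt{1-r}\cos\theta,\sqrt{1-r}\sin\theta),
$$
and so it is the image of a test disc.

Suppose that $v_p(L_j(\zeta_j))=1$. By Hopf's lemma, $c:=\zeta_j(v_p\circ L_j)'(\zeta_j)>0$. Hence $L_j(t)\in\Sigma_p$ for some $t=\zeta_j(1-r/c+O(r^2))\in\Di$. Taking $j=0$, we see that $L_0$ meets every $\Sigma_p$. Taking $j\ge1$ and $p=L_j(\zeta_j)$, we obtain points $t_j$ satisfying (1). They tend to $\zeta_j$ nontangentially, so $|\zeta-\zeta_j|\le C|\zeta-t_j|$ on $\To$. By dominated convergence, $\cE_{t_j}(H\circ L_j)\to\cE_{\zeta_j}(H_2\circ L_j)$.

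{\em Step 3, the bidisc.} Let $P_i\subset\To$ be the set of $i$-th coordinates of points of $P$. The function $M_i(w)=\sum_{a\in P_i}(a+w)/(a-w)$ maps $\Di$ properly onto the right half-plane $\Pi$. Put
$$
H(z)=H_2(z)\big(1-r^2M_1(z_1)M_2(z_2)\big).
$$
The map $H_1$ vanishes on the hyperplanes $z_i=a$, $a\in P_i$, so $H_1M_1M_2$ is holomorphic near $\Ob$. Therefore $H\circ\alpha$ is a bump, and $H=H_2+O(r^2)$ on $\Ob$. The map $H$ vanishes on
$$
\Sigma=\{z\in\Di^2:\ rM_1(z_1)=1/(rM_2(z_2))\}.
$$
This is the fibre product of the finite branched coverings $rM_1$ and $1/(rM_2)$ of $\Pi$. For small $r$ their sets of critical values are disjoint, so $\Sigma$ is smooth. Simple loops around the critical values of either covering act trivially on the fibre of the other, and so they generate a transitive group on its own fibre. The monodromy is thus transitive on the product of the fibres, and $\Sigma$ is connected. It is the interior of a compact bordered Riemann surface, and $z_1,z_2$ extend across the border, where they are unimodular. Hence the universal covering map $\Di\to\Sigma$ is a test disc.

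For $0\le j\le k$ we can write $1/(M_1M_2)\circ L_j=f_j^2$ near $\zeta_j$, where $f_j$ is holomorphic and $f_j(t)=c_j(1-t/\zeta_j)+O(|t-\zeta_j|^2)$ with $c_j>0$. Solving $f_j(t)=r$ gives $t_j=\zeta_j(1-r/c_j+O(r^2))$ with $L_j(t_j)\in\Sigma$. This proves (1). As in the ball, $\cE_{t_j}(H_2\circ L_j)\to\cE_{\zeta_j}(H_2\circ L_j)$. Finally,
$$
\cE_{t_j}((H-H_2)\circ L_j)=\frac{O(r^4)}{1-|t_j|^2}=O(r^3).
$$
\fin

\section{A Maximum Principle for Copies of a Bump.}

{\bf 3.1.} Let $V$ be a test disc and $\zeta\in T_V$. By Hopf's lemma, $\langle\zeta V'(\zeta),V(\zeta)\rangle>0$ in the ball, and $\zeta V_i'(\zeta)/V_i(\zeta)>0$, $i=1,2$, in the bidisc. This has two consequences.

First, $T_V$ is covered by countably many closed arcs $I\subset T_V$ on each of which $d(V(\zeta),V(\zeta'))\ge c_I|\zeta-\zeta'|$ with $c_I>0$. We call such arcs {\em short}.

Second, there is $\alpha_\zeta\in\Aut$ such that the line $\alpha_\zeta\circ\Delta$ has the same value and derivative at $t=1$ as $t\mapsto V(\zeta t)$. Indeed, $\Aut$ acts transitively on the boundary $1$-jets satisfying the above inequalities. For $\zeta$ in a fixed short arc, we can and do choose the $\alpha_\zeta$ in a compact subset of $\Aut$. Put
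$$
\tau_{\zeta,h}:=\alpha_\zeta\circ\sigma_h .
$$
The points $\tau_{\zeta,h}(0)$ and $V((1-h)\zeta)$ are $O(h^2)$ apart, and at distance at least $ch$ from $\partial\Omega$. By Cauchy's estimate,
\begin{equation}\label{base}
|g(\tau_{\zeta,h}(0))-g(V((1-h)\zeta))|\le Ch\sup_\Omega|g|
\end{equation}
for bounded holomorphic maps $g$ and small $h$, uniformly in $\zeta\in I$.

\begin{Lm}\label{batch}
Let $H$ be a bump, $I$ a short arc of $V$, $Y\subset\Ob\setminus Z$ a compact set, and $\eps>0$. There are $R,C\ge1$ with the following property. For every $h\in(0,1)$ and every $Rh$-separated set $A\subset I$, the sum $B=\sum_{\zeta\in A}H\circ\tau_{\zeta,h}^{-1}$ satisfies
\begin{description}
\item[{\rm(a)}] $\dist(B(z),H(\Ob))\le\eps$ for $z\in\Ob$;
\item[{\rm(b)}] $|B\circ\tau_{\zeta,h}-H|\le\eps$ on $Y$ for $\zeta\in A$;
\item[{\rm(c)}] $|B(z)|\le Ch/\delta^2$ if $z\in\Ob$ and $d(z,V(\zeta))\ge\delta$ for all $\zeta\in A$;
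\item[{\rm(d)}] $|B|\le C\sqrt h$ on $V(I)$.
\end{description}
In particular, as $h\to0$, $B$ tends to zero boundedly at every point of $\Ob$, and uniformly on compact subsets of $\Omega$.
\end{Lm}
\Pf For $w\in\Db$ and $a=1-h$ we have
$$
1+\frac{w-a}{1-aw}=\frac{h(1+w)}{1-aw},\qquad|1-aw|\ge\max\{h,|1-w|/2\}.
$$
The form of $b$ therefore gives
\begin{equation}\label{major}
|H(\tau_{\zeta,h}^{-1}(z))|\le C\,|\lambda(\tau_{\zeta,h}^{-1}(z))|\,\frac{h^2}{(h+d(z,V(\zeta)))^2}.
\end{equation}
We may assume that $A\neq\emptyset$. Given $z$, let $\zeta_*\in A$ minimize $d(z,V(\zeta))$. Then $c_I|\zeta-\zeta_*|\le4d(z,V(\zeta))$ for all $\zeta\in A$. So the term corresponding to the $k$-th point of $A$ on either side of $\zeta_*$ is at most $C(Rk)^{-2}$, with $C$ independent of $R$. For large $R$ these terms add up to at most $\eps$, which proves (a). If $z\in\tau_{\zeta,h}(Y)$, then $d(z,V(\zeta))\le Ch$ by (\ref{contr}). For large $R$ this forces $\zeta_*=\zeta$, which proves (b). Since $A$ has $O(1/h)$ points, (c) follows from (\ref{major}).

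Finally let $z=V(\zeta')$, $\zeta'\in I$. Then $\alpha_\zeta^{-1}(z)=\Delta(\zeta'/\zeta)+O(|\zeta'-\zeta|^2)$. Also $\lambda\circ\Delta=0$ and $|\lambda\circ\sigma_h^{-1}|\le2|\lambda|/h$ on $\Ob$. Thus $|\lambda(\tau_{\zeta,h}^{-1}(z))|\le C|\zeta'-\zeta|^2/h$, and by (\ref{major}) every term of $B(z)$ is at most $Ch$. Hence
$$
|B(z)|\le Ch+C\sum_{k\ge1}\min\{h,k^{-2}\}\le C'\sqrt h .
$$
\fin

\noindent{\bf 3.2.} The next proposition produces many copies of $H$. On one of them, the oscillation of an arbitrary bounded map is controlled by that of $H$.

\begin{Prop}\label{force}
Let $H$ be a bump, $x\in\Co^N$, $\cL$ a finite family of lines, and $s,\eta>0$. Let $(L_j,t_j)\in\cL\times\Di$ be finitely many pairs such that each $L_j(t_j)$ is $H$-linked to $0$. Then there are a countable set $\cT\subset\Aut$ and a sequence $F_n\in\cO(\Ob,\Co^N)$ such that
\begin{description}
\item[{\rm(1)}] $\dist(F_n(z),x+H(\Ob))\le2s$ for all $n$ and $z\in\Ob$;
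\item[{\rm(2)}] for each $\tau\in\cT$ and $L\in\cL$, $\|F_n\circ\tau\circ L-x-H\circ L\|_2\le2s$ for all large $n$;
\item[{\rm(3)}] for each $l$ and $G\in\cB_l$ there is $\tau\in\cT$ such that, for all $j$,
$$
\cE_{t_j}\big(G\circ\tau\circ L_j-G(\tau(0))\big)\le4s^{-2}\,\cE_{t_j}(H\circ L_j)+\eta .
$$
\end{description}
\end{Prop}
\Pf Let $\cV$ be a finite family of test discs containing $\Delta$, the lines of $\cL$, and the discs of fixed chains linking $0$ to the points $L_j(t_j)$. Let $0<\eps<s/8$; this number will be fixed at the end. Choose a compact $Y\subset\Ob\setminus Z$ with
\begin{equation}\label{Y}
m\{\zeta:V(\zeta)\notin Y\}\le\eps^2(2\sup_{\Ob}|H|+3s)^{-2}\qquad(V\in\cV).
\end{equation}

{\em The construction.} We define maps $F_n$ and increasing finite sets $\cT_n$, starting from $F_0=x+H$ and $\cT_0=\{{\rm id}\}$. Each $\tau\in\cT_n$ receives a vector $c_\tau$, with $c_{\rm id}=x$. We put $\cT=\bigcup\cT_n$.

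For each $V\in\cV$ fix a countable cover of $T_V$ by short arcs. A {\em task} is a pair $(\widetilde V,I)$, where $\widetilde V=\tau\circ V$ with $\tau\in\cT$ and $V\in\cV$, and $I$ is an arc of the cover of $T_V$. This arc is short for $\widetilde V$ as well. To each task we attach, once and for all, the number $R$ given by Lemma \ref{batch} for $H,\widetilde V,I,Y,\eps$. At each step we perform one task with $\tau\in\cT_n$. By a diagonal enumeration we arrange that every task is performed infinitely often.

Suppose that the task at step $n$ is $(\widetilde V,I)$. For small $h=h_n$ take a maximal $Rh$-separated subset of $I$, and let $A_n$ consist of those of its points where $|F_n\circ\widetilde V-x|<s$. Let $B$ be the corresponding sum from Lemma \ref{batch}, and put
$$
F_{n+1}=F_n+B,\qquad\cT_{n+1}=\cT_n\cup\{\tau_{\zeta,h}:\zeta\in A_n\},\qquad c_{\tau_{\zeta,h}}=F_n(\widetilde V(\zeta)).
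$$
By Lemma \ref{batch}, dominated convergence, (\ref{contr}), and the continuity of $F_n$, we can choose $h<2^{-n}$ so small that
\begin{description}
\item[{\rm(i)}] $\|B\circ\tau\circ V\|_2\le2^{-n-1}\eps$ for $\tau\in\cT_n$ and $V\in\cV$;
\item[{\rm(ii)}] $|B|\le2^{-n-1}\eps$ on $(1-2^{-n})\Ob$ and on the set where $|F_n-x|\ge s+\eps$;
\item[{\rm(iii)}] $|F_n\circ\tau-c_\tau|\le\eps$ on $Y$ for each new $\tau$;
\item[{\rm(iv)}] $|F_n(\widetilde V(\zeta))-F_n(\widetilde V(\zeta'))|\le2^{-n}$ if $\zeta,\zeta'\in I$ and $|\zeta-\zeta'|\le Rh$.
\end{description}

If $|F_n(z)-x|<s+\eps$, then $F_{n+1}(z)$ is within $s+2\eps$ of $x+H(\Ob)$, by Lemma \ref{batch}(a). Otherwise $|F_{n+1}(z)-F_n(z)|\le2^{-n-1}\eps$. So all values stay within $s+3\eps$ of $x+H(\Ob)$, which proves (1).

When $\tau$ is created at step $n$, we have $|F_{n+1}\circ\tau-c_\tau-H|\le2\eps$ on $Y$, by (iii) and Lemma \ref{batch}(b). Together with (1), (\ref{Y}) and (i), this gives
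\begin{equation}\label{copy}
\|F_n\circ\tau\circ V-c_\tau-H\circ V\|_2\le4\eps\qquad(\tau\in\cT_n,\ V\in\cV).
\end{equation}
Since $|c_\tau-x|<s$, (2) follows.

By (ii), the $F_n$ converge locally uniformly in $\Omega$ to a bounded holomorphic map $F$. By (i), $F_n\circ\tau\circ V\to F\circ\tau\circ V$ in the Hardy space $H^2$ and almost everywhere on $\To$. In particular (\ref{copy}) holds for $F$ and all $\tau\in\cT$.

{\em The boundary inequality.} Let $G\in\cB_l$, and put
$$
\Lambda=2s^{-2},\qquad U=|G|^2-\Lambda|F-x|^2,\qquad\mu=\sup_{\tau\in\cT}U(\tau(0)).
$$
By (\ref{copy}) with $\tau={\rm id}$ and $V=\Delta$, we have $|F(0)-x|\le4\eps$. So $-1\le\mu\le1$. We claim that for every $\widetilde V=\tau\circ V$ with $\tau\in\cT$, $V\in\cV$,
\begin{equation}\label{bdry}
U\circ\widetilde V\le\mu\quad\mbox{a.e. on }\To .
\end{equation}
Let $\zeta\in T_V$ be a point at which $F\circ\widetilde V$ and $G\circ\widetilde V$ have nontangential limits and $F_n\circ\widetilde V\to F\circ\widetilde V$. If $|F\circ\widetilde V(\zeta)-x|\ge s$, then $U\circ\widetilde V(\zeta)\le-1\le\mu$.

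Otherwise, choose an arc $I\ni\zeta$ of the cover, and consider the steps $n$ at which $(\widetilde V,I)$ is performed. At each of them the maximal separated set has a point $\zeta_n$ within $Rh_n$ of $\zeta$. By (iv), $\zeta_n\in A_n$ for large $n$. Since $R$ does not depend on $n$, the points $(1-h_n)\zeta_n$ tend to $\zeta$ nontangentially. Now (\ref{base}) gives $U\circ\widetilde V(\zeta)=\lim U(\tau_{\zeta_n,h_n}(0))\le\mu$. This proves (\ref{bdry}).

{\em Choice of the copy.} Take $\tau\in\cT$ with $U(\tau(0))>\mu-\eps$. Write $f=F\circ\tau$, $g=G\circ\tau$ and $D=\mu-U\circ\tau$, so that $D(0)<\eps$. For $t\in\Di$ and $u\in H^2$ let $dm_t=(1-|t|^2)|\zeta-t|^{-2}dm$ and
$$
\Var_t(u)=\int|u|^2dm_t-|u(t)|^2=\min_c\int|u-c|^2dm_t .
$$
For $V\in\cV$ we have the identity
\begin{equation}\label{ident}
N_V(t):=D(V(t))+\Lambda\Var_t(f\circ V)=\int D\circ V\,dm_t+\Var_t(g\circ V).
\end{equation}
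By (\ref{bdry}), the integrand on the right is nonnegative. Given $t,t'\in\Di$, we have $m_t\le Cm_{t'}$ with $C=C(t,t')$. Hence
$$
D(V(t))\le N_V(t)\le CN_V(t'),\qquad|g(V(t))-g(V(t'))|^2\le CN_V(t').
$$
If $H\circ V\equiv0$, then $\Var_{t'}(f\circ V)=O(\eps^2)$ by (\ref{copy}), so $N_V(t')\le D(V(t'))+O(\eps^2)$. Proceeding along the chains from $0$, we obtain
$$
D(L_j(t_j))\le C\eps,\qquad|g(L_j(t_j))-g(0)|^2\le C\eps .
$$
Here and below $C$ is independent of $\eps$, $l$ and $G$. Apply (\ref{ident}) and (\ref{copy}) once more, with $V=L_j$:
$$
\int|g\circ L_j-g(0)|^2dm_{t_j}\le N_{L_j}(t_j)+C\eps\le2\Lambda\int|H\circ L_j|^2dm_{t_j}+C\eps .
$$
Dividing by $1-|t_j|^2$, we get (3) if $\eps$ was chosen small enough.\fin

\section{Proof of an Identification Theorem.}

In this section we combine Propositions \ref{link} and \ref{force}. It is essential below that $W_1$ does not depend on $\eps$, and that $\delta$ does not depend on $F$ or on the number of lines.

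\begin{Th}\label{identify}
Let $W\subset\Co^N$ be a simply connected domain and let $W_0\Subset W$ be open. There is an open set $W_1\Subset W$ such that, for each $\eps>0$, some $\delta>0$ has the following property.

Let $F\in\cO(\Ob,W_0)$, $x\in\Co^N$ and $l\ge1$. Let $\cL$ be a finite family of lines, and put $\cL_0=\{L\in\cL:\|F\circ L-x\|_2<\delta\}$. Then there are $F'\in\cO(\Ob,W_1)$ and a finite set $\cT\subset\Aut$ such that
\begin{description}
\item[{\rm(1)}] $\|F'\circ\tau\circ L-F\circ L\|_2<\eps$ for all $\tau\in\cT$ and $L\in\cL$;
\item[{\rm(2)}] for each $G\in\cB_l$ there is $\tau\in\cT$ with $|G(\tau(L(0)))-G(\tau(L'(0)))|<\eps$ for all $L,L'\in\cL_0$.
\end{description}
\end{Th}

\noindent{\bf 4.1.} First we arrange that $F$ takes the exact value $x$ at many boundary points of each line of $\cL_0$.

\begin{Lm}\label{sites}
Let $F\in\cO(\Ob,\Co^N)$ and $\rho,\delta>0$. Let $\cL_0$ be a finite family of lines with distinct images such that $\|F\circ L-x\|_2<\delta$ for $L\in\cL_0$. For every large odd $n$ there are $F^\sharp\in\cO(\Ob,\Co^N)$ with $|F^\sharp-F|\le3\rho$ on $\Ob$, and sets $A_L$ of $n$-th roots of unity, such that for each $L\in\cL_0$:
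\begin{description}
\item[{\rm(a)}] the arcs of length $2\pi/n$ centered at the points of $A_L$ cover $\To$ up to a set of measure at most $2\delta^2/\rho^2$;
\item[{\rm(b)}] $F^\sharp(L(\omega))=x$ and $\cE_\omega(F^\sharp\circ L-x)\le33\rho^2n$ for $\omega\in A_L$.
\end{description}
\end{Lm}
\Pf The boundaries of two of the lines meet in a finite set. Consider the open set of $\zeta\in\To$ such that $|F(L(\zeta))-x|<\rho$ and $L(\zeta)$ lies on the boundary of no other line of $\cL_0$. It has measure at least $1-\delta^2/\rho^2$. Let $\theta_L:\To\to[0,1]$ be smooth, supported in this set, and equal to $1$ near a compact set of measure at least $1-2\delta^2/\rho^2$. Let $A_L$ consist of the $n$-th roots of unity at which $\theta_L=1$. Then (a) holds for large $n$. The compact sets $K_L=L({\rm supp}\,\theta_L)$ are pairwise disjoint.

Let $f_{L,n}$ be the trigonometric polynomial of degree less than $n/2$ which agrees with $f_L=\theta_L\cdot(F\circ L-x)$ at the $n$-th roots of unity. Since $f_L$ is smooth, $f_{L,n}\to f_L$ uniformly. The polynomial $q_L=\zeta^nf_{L,n}$ has degree less than $2n$, agrees with $f_L$ at these roots, and satisfies
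$$
|q_L(t)|\le|t|^{n/2}\int|f_{L,n}|\,dm_t\qquad(t\in\Di).
$$
For $L=\alpha\circ\Delta$ put $\ell_L(z)=\langle\alpha^{-1}(z),e\rangle$. Then $\ell_L\circ L={\rm id}$, and $|\ell_L|<1$ on $\Ob\setminus L(\To)$. As $n\to\infty$, the map $q_L\circ\ell_L$ is therefore bounded by $\rho+o(1)$ and tends to zero uniformly outside any neighbourhood of $K_L$. In a fixed neighbourhood of $K_{L'}$, $L'\ne L$, it is exponentially small together with its first derivatives. So
$$
F^\sharp=F-\sum_Lq_L\circ\ell_L
$$
satisfies $|F^\sharp-F|\le2\rho$, and $F^\sharp(L(\omega))-x$ is exponentially small for $\omega\in A_L$.

To remove these errors, add to each $q_L$ a sum $\sum_{\omega\in A_L}y_{L,\omega}k_\omega$, where $k_\omega(t)=n^{-1}\sum_{n/2<j<3n/2}(t/\omega)^j$. The conditions $F^\sharp(L(\omega))=x$ form a linear system of size $O(n)$ for the vectors $y_{L,\omega}$. Its matrix is exponentially close to the identity. Its solution is thus exponentially small, and so are the added terms and their first derivatives. In particular $|F^\sharp-F|\le3\rho$ after this correction.

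Now $|q_L|\le2\rho$, so $|q_L'|\le4n\rho$ on $\Db$ by Bernstein's inequality. Hence for $\omega\in A_L$ and $\zeta\in\To$,
$$
|F^\sharp(L(\zeta))-x|\le C|\zeta-\omega|+4\rho\min\{1,n|\zeta-\omega|\},
$$
with $C$ independent of $n$. Since $\int\min\{|\zeta-\omega|^{-2},n^2\}\,dm\le n$, we get $\cE_\omega(F^\sharp\circ L-x)\le2C^2+32\rho^2n$. This proves (b).\fin

\noindent{\bf 4.2. Proof of Theorem \ref{identify}.} Choose open sets $W_0\Subset W'\subset W''\Subset W_1\Subset W$ satisfying (\ref{loops}). This is possible because $W'$ lies in a compact connected polyhedron in $W$, whose fundamental group has finitely many generators, each contractible in $W$. Next choose positive numbers $s$ and $\rho$ with
$$
s<\min\{1,\ \eps/8,\ \tfrac12\dist(W'',\partial W_1)\},\qquad\rho<\min\{s,\ \tfrac13\dist(W_0,\partial W')\},
$$
and then $\delta<\rho/2$. We also require $\rho/s$ and $\delta/\rho$ to be small in terms of $\eps$, as specified after (\ref{final}).

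We may assume that $\cL_0\ne\emptyset$. The family $\cB_l$ is equicontinuous and $\Aut$-invariant. So it suffices to prove (2) with $\eps/2$ for lines sufficiently close to those of $\cL_0$. We replace the lines of $\cL_0$ by such lines with distinct images, still satisfying $\|F\circ L-x\|_2<\delta$, and add these to $\cL$.

Lemma \ref{sites} gives $n$, $F^\sharp\in\cO(\Ob,W')$ and nonempty sets $A_L$. Put $\eta=\min\{\rho^2,1/n\}$. Apply Proposition \ref{link} to $F^\sharp$ and the pairs $(L,\omega)$, where $L\in\cL_0$ and $\omega\in A_L$. We get $H$, $\alpha$ and points $t_{L,\omega}$. Then apply Proposition \ref{force} to the bump $H\circ\alpha$, the lines $\alpha^{-1}\circ L$ and these points. Replace each resulting automorphism $\tau$ by $\tau\circ\alpha^{-1}$. We obtain maps $F_j\in\cO(\Ob,W_1)$ and a countable set $\cT'\subset\Aut$ such that, for $\tau\in\cT'$, $L\in\cL$ and all large $j$,
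\begin{equation}\label{keep}
\|F_j\circ\tau\circ L-F\circ L\|_2\le2s+\eta+3\rho<\eps .
\end{equation}
Moreover, for each $G\in\cB_l$ there are $\tau\in\cT'$ and a vector $c$, $|c|\le1$, with
$$
\cE_{t_{L,\omega}}(G\circ\tau\circ L-c)\le4s^{-2}(33\rho^2n+\eta)+\eta\le140\,\rho^2n/s^2
$$
for all our pairs $(L,\omega)$.

On the arc of length $2\pi/n$ centered at $\omega$ we have $|\zeta-t_{L,\omega}|\le5/n$. So the integral of $|G\circ\tau\circ L-c|^2$ over this arc is at most $3500\rho^2/(s^2n)$. Summing over the at most $n$ arcs and using Lemma \ref{sites}(a), we get
\begin{equation}\label{final}
|G(\tau(L(0)))-c|^2\le\|G\circ\tau\circ L-c\|_2^2\le3500\,\rho^2/s^2+8\,\delta^2/\rho^2\qquad(L\in\cL_0).
\end{equation}
Our last requirement on $\rho$ and $\delta$ is that the right side be less than $(\eps/4)^2$. Then the inequalities in (2) hold with $\eps/2$.

For fixed $\tau$, these strict inequalities define an open subset of $\cB_l$, and $\cB_l$ is compact in the topology of locally uniform convergence. Hence a finite set $\cT\subset\cT'$ suffices for (2). By (\ref{keep}) we may take $F'=F_j$ with $j$ large.\fin

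\section{Proof of the Retraction Theorem.}

{\bf 5.1.} Put $\cD=\Di$ if $\Omega=\Ba$, and $\cD=(-1,1)$ if $\Omega=\Di^2$. There are holomorphic maps $\kappa:\Omega\to\Di$ and $\psi:\Di\to\Omega$, and lines $L_t$, $t\in\cD$, such that
$$
L_t(0)=\psi(t),\qquad\kappa\circ L_t\equiv t ,
$$
and $\kappa$ extends continuously to all but finitely many points of $L_t(\To)$.

In the ball, take $\kappa=z_1$, $\psi=\Delta$ and $L_t(\zeta)=(t,\sqrt{1-|t|^2}\,\zeta)$. In the bidisc, identify $\Omega$ with $\Pi^2$. Identify the disc of the variable $t$ with the strip $|{\rm Im}\,t|<\pi$, so that $\cD$ becomes $\Ro$. Then take
$$
\kappa=\log z_1-\log z_2,\qquad\psi(t)=(\exp(t/2),\exp(-t/2)),\qquad L_t(\zeta)=\frac{1+\zeta}{1-\zeta}\,\psi(t).
$$

\begin{Prop}\label{config}
Let $W\subset\Co^N$ be a simply connected domain and $\varphi_1,\dots,\varphi_k\in\cO(\Db,W)$. Let $A\subset\cD$ be finite, $l\ge1$ and $\eps>0$. There are $F\in\cO(\Ob,W)$ and finitely many $k$-tuples $(\psi_1,\dots,\psi_k)$ of holomorphic maps $\Di\to\Omega$ such that
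\begin{description}
\item[{\rm(1)}] every tuple satisfies $|F(\psi_i(t))-\varphi_i(t)|<\eps$ for all $i$ and $t\in A$;
\item[{\rm(2)}] for each $G\in\cB_l$, some tuple satisfies $|G(\psi_i(t))-G(\psi_j(t'))|<\eps$ whenever $t,t'\in A$ and $\varphi_i(t)=\varphi_j(t')$.
\end{description}
\end{Prop}
\Pf Let $x_1,\dots,x_n$ be the distinct values $\varphi_i(t)$, $t\in A$. Take a domain $W_0\Subset W$ containing all the $\varphi_i(\Db)$. Obtain $W_1,\dots,W_n$ from it by successive applications of Theorem \ref{identify}. Put $\delta_n=\eps$. Going backwards, choose a positive $\delta_{\nu-1}\le\delta_\nu/2$ not exceeding the $\delta$ which that theorem provides for $W_{\nu-1}$ and accuracy $\delta_\nu/2$.

We first find $F_0\in\cO(\Ob,W_0)$ and $\alpha_1,\dots,\alpha_k\in\Aut$ with
\begin{equation}\label{start}
\|F_0\circ\alpha_i\circ L_t-\varphi_i(t)\|_2<\delta_0\qquad(1\le i\le k,\ t\in A).
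\end{equation}
For $r<1$ close to $1$, the map $f_i(z)=\varphi_i(\kappa(rz))$ on $\Ob$ satisfies $\|f_i\circ L_t-\varphi_i(t)\|_2<\delta_0$ for $t\in A$. This settles the case $k=1$. Suppose that $f$ satisfies (\ref{start}) for $i<k$. Apply Lemma \ref{glue}, with a small accuracy $\eps'$, to the maps $f(y)$ and $f_k(y')$ of $(y,y')\in\Ob\times\Ob$. Put
$$
F_0(z)=J\big(z,\sigma_h^{-1}(z),\langle z,e\rangle\big),\qquad\alpha_k=\sigma_h .
$$
Then $|F_0-f|<\eps'$ outside a neighbourhood of $e$ which shrinks to $e$ with $\eps'$. As $W_0$ is bounded, (\ref{start}) holds for $i<k$ and all $h$ once $\eps'$ is small. As $h\to0$, $F_0\circ\sigma_h\to f_k$ boundedly on $\Ob\setminus Z$. This gives (\ref{start}) for $i=k$.

Put $\cT_0=\{{\rm id}\}$. We construct $F_\nu\in\cO(\Ob,W_\nu)$ and finite sets $\cT_\nu\subset\Aut$ such that
\begin{description}
\item[{\rm(a)}] $\|F_\nu\circ\tau\circ\alpha_i\circ L_t-\varphi_i(t)\|_2<\delta_\nu$ for all $\tau\in\cT_\nu$, all $i$, and $t\in A$;
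\item[{\rm(b)}] for each $G\in\cB_l$ there is $\tau\in\cT_\nu$ such that the maps $\psi_i=\tau\circ\alpha_i\circ\psi$ satisfy (2) whenever the common value $\varphi_i(t)=\varphi_j(t')$ is one of $x_1,\dots,x_\nu$.
\end{description}
Given $F_{\nu-1}$ and $\cT_{\nu-1}$, apply Theorem \ref{identify} with accuracy $\delta_\nu/2$ to $F_{\nu-1}$, the value $x_\nu$, and all the lines $\tau\circ\alpha_i\circ L_t$ with $\tau\in\cT_{\nu-1}$, $t\in A$. It yields $F_\nu$ and a finite set $\cT$. Put $\cT_\nu=\{\tau'\circ\tau:\tau'\in\cT,\ \tau\in\cT_{\nu-1}\}$. Then (a) holds, since $\delta_{\nu-1}+\delta_\nu/2\le\delta_\nu$.

By (a) at the previous stage, all the lines with $\varphi_i(t)=x_\nu$ belong to $\cL_0$. So, given $G$, we can first choose $\tau'\in\cT$ which handles the value $x_\nu$ for all $\tau\in\cT_{\nu-1}$ simultaneously. We then choose $\tau$ by applying the induction hypothesis to $G\circ\tau'$. This proves (b).

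Take $F=F_n$ and the tuples $(\tau\circ\alpha_i\circ\psi)_i$, $\tau\in\cT_n$. Then (1) follows from (a), and (2) from (b).\fin

\noindent{\bf 5.2.} Let $X$ and $W$ be as in Theorem \ref{main}, and let $E$ be the space containing $W$. Choose finite-dimensional subspaces $E_1\subset E_2\subset\cdots$ with dense union, such that each $W\cap E_j$ is a simply connected domain in $E_j$. (If $E=\Co^N$, take $E_j=E$.) Let $E_\Qo\subset\bigcup E_j$ be a countable dense $\Qo(i)$-linear subspace of $E$. Let $\varphi_1,\varphi_2,\dots$ be all the polynomials with coefficients in $E_\Qo$ which map $\Db$ into $W$. Let $t_1,t_2,\dots$ be the points of $\cD\cap\Qo(i)$.

For each $\nu$, the discs $\varphi_1,\dots,\varphi_\nu$ lie in some $W\cap E_{j(\nu)}$, with $j(\nu)$ increasing. Give $E_{j(\nu)}$ a Euclidean norm dominating that of $E$. Apply Proposition \ref{config} to these discs with $A=\{t_1,\dots,t_\nu\}$, $l=\nu$ and $\eps=1/\nu$. We get a map $F_\nu$ and finitely many tuples, which we call tuples of level $\nu$. Let $Y_\nu\subset\Omega$ be the finite set of their values at $t_1,\dots,t_\nu$.

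We now join the $F_\nu$ into one map. We select inductively pairs $(\iota^{(\nu)},\pi^{(\nu)})$ from the sequence in (\ref{adm}), and maps
$$
F^{(\nu)}=J_\nu(\pi^{(1)},\dots,\pi^{(\nu)},\gamma):X\to W,\qquad J_\nu\in\cO(\Ob^{\,\nu}\times\Db,W\cap E_{j(\nu)}),
$$
starting with a constant $J_0$. Each $F^{(\nu)}(X)$ lies in a compact subset of $W$. Let $r_\nu\in(0,1)$ be less than its distance from $E\setminus W$.

Let $X_1\subset X_2\subset\cdots$ be compact sets whose interiors exhaust $X$. We enlarge them as we go, so that $X_\nu$ contains $\iota^{(k)}(Y_k)$ for $k<\nu$. At step $\nu$, apply Lemma \ref{glue} on $\Ob^{\,\nu}\times\Db$ to
$$
f_0(y,\zeta)=J_{\nu-1}(y_1,\dots,y_{\nu-1},\zeta),\qquad f_1(y,\zeta)=F_\nu(y_\nu),
$$
and put $J_\nu(y,\zeta)=J(y,\zeta,\zeta)$. Since $|1-\gamma|$ is bounded below on $X_\nu$, we can ensure, whatever $\pi^{(\nu)}$ is, that
$$
\|F^{(\nu)}-F^{(\nu-1)}\|\le2^{-\nu}\min_{k<\nu}r_k\quad\mbox{on }X_\nu .
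$$
By (\ref{adm}) and the Schwarz--Pick lemma, $\gamma\circ\iota_k\to1$ and $\pi_k\circ\iota_k\to{\rm id}$ on $Y_\nu$. Since $J_\nu(y,1)=F_\nu(y_\nu)$ and $J_\nu$ is uniformly continuous, we can then choose the pair $(\iota^{(\nu)},\pi^{(\nu)})$ so that $\|F^{(\nu)}\circ\iota^{(\nu)}-F_\nu\|<1/\nu$ on $Y_\nu$.

The maps $F^{(\nu)}$ converge locally uniformly to a holomorphic map $F:X\to W$. For every tuple of level $\nu$,
\begin{equation}\label{lift}
\|F(\iota^{(\nu)}(\psi_i(t_j)))-\varphi_i(t_j)\|\le3/\nu\qquad(i,j\le\nu).
\end{equation}

\noindent{\bf 5.3.} Let $\cG$ be a finite nonempty subset of $H^\infty(X)$. Put $c=1+\sum_{u\in\cG}\|u\|_\infty$ and choose $\nu\ge c|\cG|$. The functions $c^{-1}u\circ\iota^{(\nu)}$, $u\in\cG$, completed by zeros, form an element of $\cB_\nu$. Take a tuple of level $\nu$ given for it by Proposition \ref{config}(2), and put $\Psi_i^\cG=\iota^{(\nu)}\circ\psi_i$. Then
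\begin{equation}\label{match}
|u(\Psi_i^\cG(t))-u(\Psi_j^\cG(t'))|\le1/|\cG|
\end{equation}
whenever $u\in\cG$, $i,j\le\nu$, $t,t'\in\{t_1,\dots,t_\nu\}$ and $\varphi_i(t)=\varphi_j(t')$.

Fix an ultrafilter on the directed set of all $\cG$ which contains all its tails. For $u\in H^\infty(X)$, let $u_i$ be the limit of $u\circ\Psi_i^\cG$ along it. By Montel's theorem, $u\mapsto u_i$ is a unital contractive homomorphism $H^\infty(X)\to H^\infty(\Di)$. By (\ref{match}), the formula
$$
\tilde u(\varphi_i(t_j)):=u_i(t_j)
$$
defines a function $\tilde u$ on $W\cap E_\Qo$. By (\ref{lift}), if $u=f\circ F$ with $f\in H^\infty(W)$, then $\tilde u=f$ there.

Let $x,y\in W\cap E_\Qo$ with $\|x-y\|<r<\dist(x,E\setminus W)$. For rational $q\in(\|x-y\|/r,1)$, the map $t\mapsto x+t(y-x)/q$ is one of the $\varphi_i$. Schwarz's lemma then gives $|\tilde u(x)-\tilde u(y)|\le2q\|u\|_\infty$. Thus $\tilde u$ extends to a locally Lipschitz function on $W$. The map $u\mapsto\tilde u$ is a unital contractive homomorphism into the bounded continuous functions on $W$, and it sends $f\circ F$ to $f$. Approximating an arbitrary $\varphi\in\cO(\Db,W)$ by the $\varphi_i$ and using Montel's theorem, we see that
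\begin{equation}\label{star}
\mbox{\em $\tilde u\circ\varphi|_\cD$ extends holomorphically to $\Di$, with bound $\|u\|_\infty$.}
\end{equation}

If $\Omega=\Ba$, then $\cD=\Di$. So $\tilde u$ is continuous and holomorphic on complex lines, hence holomorphic. We put $\Phi(u)=\tilde u$, and Theorem \ref{main} is proved in this case.

\medskip
\noindent{\bf 5.4.} Let now $\Omega=\Di^2$. Retractions can be composed, and the theorem is already proved for the manifold $\Ba$. So it suffices to treat $W=\Ba$. We use the following case of the cross theorem of Bernstein and Siciak (see [Si], [JP]).

\medskip
\noindent{\bf Cross Theorem.} {\em Let $O_1,\dots,O_n\subset\Co$ be open discs or ellipses symmetric with respect to $\Ro$, and let $I_k\subset O_k\cap\Ro$ be nondegenerate compact intervals. Suppose that a function on $I_1\times\dots\times I_n$ extends, for each $k$, holomorphically in the $k$-th variable to $O_k$, with a bound independent of the other variables. Then these extensions are restrictions of one function holomorphic in a neighbourhood of $\bigcup_kI_1\times\dots\times O_k\times\dots\times I_n$.}
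\medskip

Apply (\ref{star}) to affine discs in the four real coordinate directions of $\Co^2$. The Cross Theorem shows that $\tilde u$ is real analytic on $\Ba$.

For $x,y\in\Ba$ put
$$
\varphi_{x,y}(t)=\frac{x+y}2+t\,\frac{x-y}{2i},
$$
so that $\varphi_{x,y}(i)=x$ and $\varphi_{x,y}(-i)=y$. This map sends the closure of a thin symmetric ellipse $O\supset[-i,i]$ into $\Ba$. Compose it with a conformal map $\Di\to O$ which is real on $(-1,1)$. By (\ref{star}), $\tilde u\circ\varphi_{x,y}$ extends from $O\cap\Ro$ holomorphically to $O$, with bound $\|u\|_\infty$. Let $U(x,y)$ be the value of this extension at $i$.

By uniqueness of analytic continuation, $U(x,y)$ does not depend on $O$, and $u\mapsto U(x,y)$ is a unital homomorphism. For the same reason, $U(x,y)=f(x)$ if $u=f\circ F$. We put $\Phi(u)=U(\cdot,0)$. It remains to show that $U$ is holomorphic in $x$.

Fix $(x_0,y_0)$ and an ellipse $O$ suitable for all nearby $(x,y)$. The function $\tilde u(\varphi_{x,y}(t))$ of nine real variables is real analytic near $(x_0,y_0,0)$, so it extends to a small complex polydisc about that point. In the variable $t$ it extends to $O$ with a uniform bound. By the Cross Theorem, $U$ is real analytic near $(x_0,y_0)$. Thus it is real analytic on $\Ba\times\Ba$.

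Near the origin write $\tilde u(x)=v(x,\bar x)$ with $v$ holomorphic. For small $x,y$, the extension of $\tilde u\circ\varphi_{x,y}$ is $v\big(\varphi_{x,y}(t),\overline{\varphi_{x,y}(\bar t)}\big)$, $|t|<2$. Hence $U(x,y)=v(x,\bar y)$. So $\bar\partial_xU=0$ near $(0,0)$, and by real analyticity on all of $\Ba\times\Ba$. This finishes the proof of Theorem \ref{main}.\fin

\section{Proof of Theorem \ref{mat} and of the Corollaries.}

{\bf Proof of Theorem \ref{mat}.} The Stiefel manifold of complex $n\times k$ matrices $a$ with $a^*a=I_k$ is compact and simply connected. Embed it in $\Co^{2nk}$ as the set of pairs $(a,a^*)$. Let $W$ be a bounded tubular neighbourhood of it, so small that $\|a'a-I_k\|<1/2$ for $(a,a')\in W$. The matrices $a$ and $(a'a)^{-1}a'$ have entries in $H^\infty(W)$. Take $F$ and $\Phi$ from Theorem \ref{main}, and let $A$ and $A'$ be the pullbacks of these matrices by $F$. Then $A'A=I_k$.

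Suppose that $A$ extends to $\widetilde A\in GL_n(H^\infty(X))$. Then $\Phi(\widetilde A)$ is a continuous map $W\to GL_n(\Co)$ whose first $k$ columns are $a$. Put $r=n-k\ge2$. Restrict this map to the frames consisting of the first $k-1$ standard basis vectors and a unit vector $w$ of the complementary $\Co^{r+1}$. The lower right block of order $r+1$ is then invertible and has first column $w$. Orthonormalizing its columns, we get a continuous section of the fibration $U_{r+1}\to S^{2r+1}$ with fibre $U_r$.

By the exact homotopy sequence, $\pi_{2r}(U_r)\to\pi_{2r}(U_{r+1})$ is then injective. But by Bott's theorems [Bo1], [Bo2], these groups are $\Z/r!\Z$ and $0$. This is a contradiction.\fin

\noindent{\bf Proof of Corollary \ref{rank}.} If a ring has stable rank $s<\infty$, then elementary matrices act transitively on left invertible columns of any length greater than $s$ (see [Ba]). All such columns are therefore extendable, which contradicts Theorem \ref{mat} with $k=1$. The cokernel of a left invertible, non-extendable column of length $n$ is stably free of rank $n-1$, and it is not free.\fin

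\noindent{\bf Proof of Corollary \ref{top}.} Realize the polyhedron as $K\subset\Ro^N\subset\Co^N$. Choose neighbourhoods $O\Subset O'$ of $K$ in $\Ro^N$ such that $O$ is a simply connected domain and there is a retraction $p:O'\to K$. Compact subsets of $\Ro^N$ are polynomially convex. So for small $\delta$, the polynomial hull of the closure of $W=O+i(-\delta,\delta)^N$ lies in $O'+i\Ro^N$.

Take $F$ and $\Phi$ for this $W$. The Gelfand transform $\widehat F$ maps $\cM(X)$ into that hull. The formula $j(x)(u)=\Phi(u)(x)$ defines a continuous map $j:K\to\cM(X)$ with $\widehat F\circ j={\rm id}$. Hence $p\circ{\rm Re}\,\widehat F:\cM(X)\to K$ is a left inverse of $j$. The remaining assertions follow by taking spheres for $K$.\fin

\noindent{\bf Proof of Corollary \ref{iso}.} Let $W$ be the open unit ball of a separable Banach space $E$. The map $f\mapsto df(0)$ projects $H^\infty(W)$ onto $E^*$. By Theorem \ref{main}, $E^*$ is isomorphic to a complemented subspace of $Y=H^\infty(X)$.

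Restriction to a countable dense subset of $X$ identifies $Y$ with a weak$^*$ closed subspace of $\ell^\infty$. So $Y$ and $\ell^\infty(Y)$ are duals of separable spaces. Hence $Y\cong\ell^\infty(Y)\oplus Y_0$ for some $Y_0$, and therefore $Y\cong Y\oplus Y$. Any two of our spaces are thus complemented in each other and isomorphic to their squares. By Pe\l czy\'nski's decomposition method they are isomorphic.\fin

\end{document}
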